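\documentclass[a4paper, 12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\clsp}{\overline{\operatorname{span}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\title[Classifying generalised gauge actions]{Classifying generalised gauge actions: graph algebras graded by arbitrary groups}
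\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A labelling of the edges of a countable directed graph by elements of a countable group grades both
its $C^*$-algebra and its Toeplitz algebra. We prove that if no closed path has trivial label, then
ordered equivariant $K$-theory is a complete invariant for this grading, and every isomorphism of
the invariant lifts. The group is arbitrary. This classifies, up to conjugacy, all generalised
gauge actions of tori and all generalised gauge flows with AF fixed-point algebra. It gives a
matrix criterion for conjugacy of positive generalised gauge actions on Toeplitz algebras, a
classification of Markov states on Cuntz--Krieger algebras, and a $C^*$-algebraic characterisation
of shift equivalence of Markov chains.
\end{abstract}

\maketitle

\section{Introduction}

Since the classification of unital graph $C^*$-algebras \cite{ERRS}, attention has turned to
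isomorphisms that respect extra structure, and above all to those that respect the gauge action.
The expected invariant is the one in Hazrat's conjecture \cite{Haz}, namely ordered equivariant
$K$-theory. Bratteli and Kishimoto \cite{BK} showed that it is complete for finite primitive
graphs. It is also complete for amplified graphs \cite{ERS} and for a large class of graphs with
disjoint cycles \cite{Vas}, and for finite essential graphs it determines the stable equivariant
homotopy type \cite{BDR}. For Leavitt path algebras, on the other hand, graded Morita equivalence
is governed by the finer relation of strong shift equivalence \cite{BD}.

Much less is known about \emph{generalised} gauge actions, in which different edges rotate at
different speeds, although these supply the standard dynamics of KMS theory \cite{CT, Exel}.
Brownlowe, Laca, Robertson and Sims \cite{BLRS} proved that a finite graph $E$ with no sinks is
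determined by one such action, of the torus $\TT^{E^0}$, on its Toeplitz algebra. They also showed
that the gauge action alone is not enough. This leaves open what an arbitrary generalised gauge
action remembers. The classification theorems that we know of concern limits of inner actions on AF
algebras \cite{HR}, actions with purely infinite crossed products \cite{GS}, or the much coarser
relation of cocycle conjugacy of flows \cite{Kis, Nea, Sza}.

We answer the question for every generalised gauge action whose fixed-point algebra is AF: it
remembers its ordered equivariant $K$-theory and nothing else (Theorem~\ref{thm:main}). This covers
every action that contains the gauge action, and every flow with positive edge weights. The theorem
holds for all countable graphs and for gradings by all countable groups, abelian or not and
amenable or not. For Toeplitz algebras of finite graphs with positive labels it reduces conjugacy
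to a matrix identity (Corollary~\ref{cor:toeplitz}). It also classifies the states that Markov
chains define on Cuntz--Krieger algebras, identifies the shift equivalence of Parry and Tuncel
\cite{PT, MT} with stable graded isomorphism, and gives an equivariant form of Elliott's theorem
for free actions of arbitrary groups on graphs with no closed paths
(Corollaries~\ref{cor:flows}--\ref{cor:AF}).

The ordinary gauge action is one instance of the theorem, but it does not show the main
difficulty. For a general labelling, even a simple graph algebra can have infinitely many periodic
paths that are \emph{rigid}. Each of these carries a phase that $K$-theory does not see, so the
uniqueness theorem that one would like to use is false (Example~\ref{ex:O2}). We show that the
periodic paths are the only obstruction to uniqueness, that those which are not rigid can be
absorbed, and that the rigid ones can be located in the ordered $K$-group and then matched exactly.
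The first step combines Krieger's markers \cite{Kri82} with the tower argument of \cite{HO, Ror}.
The second is a version of Berg's technique \cite{Berg}, in the spirit of \cite{Voi}. Its closest
precursor is Kishimoto's work on the shift of the gauge-invariant CAR algebra and its relatives
\cite{Kis}. The third is an interpolation argument, and it is the step that allows us to bypass the
phases.

\smallskip

\textbf{Conventions.} Graphs and groups are countable. We follow \cite{Rae}, so $s_e^*s_e =
p_{s(e)}$, and $p_v = \sum_{e \in vE^1} s_es_e^*$ when $vE^1 = r^{-1}(v)$ is finite and nonempty. A
path $\mu = \mu_1\cdots\mu_n$ has $s(\mu_i) = r(\mu_{i+1})$ and runs from $s(\mu)$ to $r(\mu)$.
Closed paths have positive length. A partial isometry $t$ goes \emph{from} $t^*t$ \emph{to} $tt^*$.
We use three facts about AF algebras without comment: projections have cancellation, $K_0$ has
Riesz interpolation, and any two unitaries in a corner are joined by a path of length at most $4$.

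\section{An example}

One would like to prove the theorem by showing that equivariant homomorphisms with the same
$K$-theory are approximately unitarily equivalent via invariant unitaries. This fails already for
the graph with one vertex and two edges.

\begin{exm}\label{ex:O2}
Let $\TT^2$ act on $\Oo_2 = C^*(s_e, s_f)$ by rotating the two generators independently. For $\zeta
\in \TT$, let $\theta$ be the automorphism with $\theta(s_e) = \zeta s_e$ and $\theta(s_f) = s_f$.
It is equivariantly homotopic to the identity. Represent $\Oo_2$ on the $\ell^2$-space of the
infinite paths, and let $\delta$ be the basis vector of $eee\cdots$. Then $s_e\delta = \delta$. The
fixed-point algebra is spanned by the $s_\mu s_\nu^*$ in which $\mu$ is a rearrangement of $\nu$.
Since $e^n$ has no other rearrangement, $\delta$ is an eigenvector for every invariant unitary $u$.
Hence $us_eu^*\delta = \delta$, and
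\[
\|us_eu^* - \theta(s_e)\| \ge |1 - \zeta|.
\]
The path $fff\cdots$ gives a second obstruction of this kind. If we grade $\Oo_2$ by the free group
on $e$ and $f$ instead, then every periodic path gives one. For the ordinary gauge action none
does.
\end{exm}

\section{The main theorem}

\begin{dfn}\label{dfn:label}
A \emph{labelling} of a graph $E$ by a group $\Gamma$ is a map $\ell : E^1 \to \Gamma$. We extend
it multiplicatively to paths, and call it \emph{acyclic} if $\ell(\mu) \ne 1$ for every closed path
$\mu$. It grades $A = C^*(E)$ by the subspaces
\[
A_g = \clsp\{s_\mu s_\nu^* : \ell(\mu)\ell(\nu)^{-1} = g\},
\]
and it grades the Toeplitz algebra $\Tt C^*(E)$ in the same way. We call elements of trivial degree
\emph{neutral}, and write $A^\circ$ for the subalgebra that they form. A homomorphism is
\emph{graded} if it preserves degrees.
\end{dfn}

The $A_g$ are the spectral subspaces of a coaction of $\Gamma$ \cite{KQR}, so the inverse of a
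graded isomorphism is graded. If $\Gamma$ is abelian, the graded homomorphisms are exactly those
that intertwine the \emph{generalised gauge actions} $\chi\cdot s_e = \chi(\ell(e))s_e$ of
$\widehat\Gamma$.

The \emph{graded stabilisation} of $A$ is $\widetilde A = A \otimes \Kk(\ell^2(\Gamma\times\NN))$,
where $a \otimes e_{(g,i),(h,j)}$ has degree $g\deg(a)h^{-1}$. We identify $A$ with the corner at
$(1,0)$. Left translation by $g$ is a unitary multiplier $\lambda_g$ of $\widetilde A$ of degree
$g$. Our invariant is the ordered group
\[
K(E,\ell) := K_0(\widetilde A^\circ),
\]
with the action of $\Gamma$ induced by $\Ad\lambda$. For abelian $\Gamma$ this is
$K_0^{\widehat\Gamma}(A)$. Its \emph{scale} is the set of classes of projections in $A^\circ$.

The algebra $\widetilde A^\circ$ is the stabilisation of the $C^*$-algebra of the skew product $E
\times_\ell \Gamma$, whose generators are the elements $s_e \otimes e_{(g,0),(g\ell(e),0)}$. So it
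is AF if and only if $\ell$ is acyclic \cite{DT}. In that case, for neutral projections $p,q \in
\widetilde A$, there is a partial isometry of degree $g$ from $p$ to $q$ if and only if $[q] =
g[p]$. If in addition $E$ is row-finite, then \cite[Theorems 3.5 and 7.1]{AMP} applied to the skew
product (compare \cite{AHLS}) shows that $K(E,\ell)^+$ is the commutative monoid with generators
$g[v]$, for $g \in \Gamma$ and $v \in E^0$, and relations
\begin{equation}\label{eq:monoid}
g[v] = \sum_{e \in vE^1} g\ell(e)[s(e)] \qquad\text{whenever } vE^1 \ne \emptyset.
\end{equation}

\begin{thm}\label{thm:main}
Let $E$ and $F$ be countable directed graphs with acyclic labellings, both denoted $\ell$, by a
countable group $\Gamma$. Put $A = C^*(E)$ and $B = C^*(F)$. Let $f : K(E,\ell) \to K(F,\ell)$ be a
$\Gamma$-equivariant order isomorphism.
\begin{enumerate}
\item\label{it:stable} The map $f$ is induced by a graded isomorphism $\widetilde A \to \widetilde
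    B$.
\item\label{it:exact} The map $f$ is induced by a graded isomorphism $A \to B$ if and only if it
    carries the scale onto the scale.
\end{enumerate}
\end{thm}

\begin{rmk}\label{rmk:toeplitz}
Graded isomorphisms clearly induce isomorphisms of the invariant, so the invariant is complete. For
unital algebras the condition in~(\ref{it:exact}) says that $f[1] = [1]$. The theorem also applies
to Toeplitz algebras. Indeed, $\Tt C^*(E)$ is the $C^*$-algebra of a graph obtained by duplicating
some of the vertices and edges of $E$ \cite[Theorem~3.7]{MuT}. The identification is graded if each
duplicate edge keeps its label, and no new closed paths appear.
\end{rmk}

We begin by reducing to a convenient class of graphs.

\begin{lem}\label{lem:corner}
Let $D$ be a graded $C^*$-algebra with $D^\circ$ AF. Let $(p_i)$ and $(q_i)$ be increasing
sequences of neutral projections such that each $[p_i]$ is dominated by some $[q_j]$, and vice
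versa. Then there is a graded isomorphism $\overline{\bigcup p_iDp_i} \to \overline{\bigcup
q_iDq_i}$ that preserves the classes of neutral projections.
\end{lem}
\begin{proof}
Pass to subsequences so that $[p_i] \le [q_i] \le [p_{i+1}]$. By cancellation there are neutral
partial isometries $w_1, w_2, \dots$, each extending its predecessor, such that $w_{2i-1}$ goes
from $p_i$ to a subprojection of $q_i$, and $w_{2i}$ goes from a subprojection of $p_{i+1}$ to
$q_i$. Take $\lim_i \Ad w_i$.
\end{proof}

Applied to approximate identities for $A^\circ$ and $B^\circ$, this lemma shows that
Theorem~\ref{thm:main}(\ref{it:stable}) implies Theorem~\ref{thm:main}(\ref{it:exact}). Next, let
$E'$ be a desingularisation of $E$ \cite{DT}, with trivial labels on the added infinite paths and
the old labels on the other edges. This labelling is acyclic, and $C^*(E)$ is a graded corner of
$C^*(E')$. The class of each new vertex is dominated by that of an old one, so
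Lemma~\ref{lem:corner} identifies the two graded stabilisations. Finally, $\widetilde A$ is itself
the algebra of a labelled graph: for each $v \in E^0$ and $(g,i) \ne (1,0)$, add a new vertex and
one edge from $v$ to it, labelled $g$.

\emph{So until the theorem is proved, we assume that $E$ and $F$ are row-finite with no sources,
and that $A$ and $B$ are already graded stabilisations, presented in this way.} In particular
$K(E,\ell) = K_0(A^\circ)$, each $g[v]$ is the class of infinitely many vertices, and the
$\lambda_g$ are multipliers of $A$.

\begin{ntn}
We write $\sigma$ for the shift on the infinite-path space $E^\infty$, and $Z(\mu)$ for the
cylinder sets. A compact open set $U \subseteq E^\infty$ determines a neutral projection $p_U$,
with class $[U]$, and every positive class has this form. We put $\mu U = \{\mu z : z \in U\}$ and
$\mu^{-1}U = \{z : \mu z \in U\}$. We say that there is an \emph{arrow of degree
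$\ell(\mu)\ell(\nu)^{-1}$} from $\nu z$ to $\mu z$. Arrows can be composed and inverted. An
\emph{injection of degree $g$} is an injective map that has, locally, the form $\nu z \mapsto \mu
z$ with $\ell(\mu)\ell(\nu)^{-1} = g$. Such a map multiplies classes by $g$.
\end{ntn}

By \cite[Lemma~4.3]{AMP}, two sums of generators are equal in $K(E,\ell)$ exactly when they can be
expanded to the same sum by applying~\eqref{eq:monoid} from left to right. Expanding corresponds to
subdividing cylinders. So for compact open sets $U$ and $V$:
\begin{itemize}
\item[(S1)] if $0 \le a \le [U]$, then $a$ is the class of a compact open subset of $U$;
\item[(S2)] if $g[U] \le [V]$, then there is an injection $U \to V$ of degree $g$.
\end{itemize}

We will often change the presentation of $A$. A \emph{Markov partition} is a partition $\Pp$ of
$E^\infty$ into compact open sets, refining $\{Z(v) : v \in E^0\}$, such that $eQ$ lies in a single
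member of $\Pp$ whenever $Q \in \Pp$ and $Q \subseteq Z(s(e))$. It determines a graph $E_\Pp$ with
vertex set $\Pp$. For each such pair $(e,Q)$, this graph has an edge labelled $\ell(e)$ from $Q$ to
the member containing $eQ$. The elements $p_Q$ and $s_ep_Q$ form a Cuntz--Krieger $E_\Pp$-family
that generates $A$. So the gauge-invariant uniqueness theorem identifies $C^*(E_\Pp)$ with $A$ as
graded algebras.

Among the closed paths that are not proper powers, fix one from each class under cyclic rotation,
and call these the \emph{circuits}. They may repeat vertices. A \emph{trap} for a circuit $c$ is a
compact open neighbourhood $P \subseteq Z(r(c))$ of $c^\infty$ such that $cP \subseteq P$. The next
lemma makes traps into vertices.

\begin{lem}\label{lem:markov}
Let $n \in \NN$, let $\Cc$ be a finite set of circuits with traps $P_c$, and put $T_c =
s_cp_{P_c}$. There are a Markov partition $\Pp$ and pairwise disjoint simple cycles $\gamma_c$ in
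$E_\Pp$, based at vertices $v_c$, with the following properties.
\begin{enumerate}
\item There is $k$ such that $s_{\gamma_c} = T_c^kT_cT_c^{*k}$.
\item Each point $\sigma^j(c^\infty)$ belongs to a vertex of $\gamma_c$.
\item Each vertex of $\gamma_c$ other than $v_c$ receives only one edge.
\item If $r(e) = v_c$ and $e$ is not on $\gamma_c$, then there is no path of length at most $n$
    from a vertex of any $\gamma_{c'}$ to $s(e)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $c[j]$ consist of the last $j$ edges of $\cdots ccc$, and put $P_c^j = c[j]P_c$. Then
$P_c^{j+|c|} \subseteq P_c^j$. Choose $j_0$ so that the finitely many points $\sigma^j(c^\infty)$
are distinguished by their first $j_0$ edges. Then for $j,j' \ge j_0$,
\begin{equation}\label{eq:disjoint}
P_c^j \cap P_{c'}^{j'} \ne \emptyset \quad\Longrightarrow\quad c = c' \text{ and } j \equiv j' \pmod{|c|}.
\end{equation}
Choose a common multiple $m > j_0 + n$ of the $|c|$ such that each $P_c^j$ with $j \le j_0$ is a
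union of cylinders of length $m$. Consider the sets $Z(v)$ together with all the sets
$\mu^{-1}P_c^j$ with $j < m + |c|$. Only finitely many of these lie in each $Z(v)$, and the family
is closed under the maps $U \mapsto e^{-1}U$. So the atoms of the Boolean ring that they generate
form a Markov partition $\Pp$. Each set in the family is either a union of cylinders of length $m$,
or one of the $P_c^j$ with $j_0 \le j < m + |c|$. By~\eqref{eq:disjoint}, the sets $P_c^j$ with $m
\le j < m + |c|$ are therefore distinct atoms. They are the vertices of a cycle $\gamma_c$ based at
$v_c = P_c^m$, and (1)--(3) hold with $k = m/|c|$.

A path as in (4) would give $z \in P_c^m \setminus P_c^{m+|c|}$ with $\sigma^iz \in P_{c'}^j$ for
some $1 \le i \le n+1$ and $j \ge m$. We have $\sigma^iz \in P_c^{m-i} \setminus P_c^{m-i+|c|}$.
But~\eqref{eq:disjoint} then forces $P_{c'}^j \subseteq P_c^{m-i+|c|}$, which is a contradiction.
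\end{proof}

By a \emph{corner isometry} we mean a homogeneous partial isometry $T$ with $TT^* \le T^*T$. The
elements $T_c$ above are examples. For corner isometries $T$ and $T'$, we write $T \sim_g T'$ if $T
= wT'w^*$ for some partial isometry $w$ of degree $g$ from $T'^*T'$ to $T^*T$. If $T$ and $T'$ have
the same degree, we write $T \approx T'$ if there are neutral partial isometries $w$ from $T^*T$ to
$T'^*T'$ that make $\|wT - T'w\|$ arbitrarily small. For $T$ and $T'$ of the same degree, the
relations $\sim_1$ and $\approx$ are unaffected if we replace $T$ and $T'$ by $T^kTT^{*k}$ and
$T'^kT'T'^{*k}$.

We can now construct homomorphisms with prescribed behaviour on finitely many circuits.

\begin{lem}\label{lem:exist}
Let $\Cc$ be a finite set of circuits of $E$ with traps $P_c$. For each $c \in \Cc$, let $T'_c \in
B$ be a corner isometry of degree $\ell(c)$ with $[T_c'^*T_c'] = f[P_c]$. Then there is a graded
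homomorphism $\phi : A \to B$ that induces $f$ and satisfies $\phi(s_cp_{P_c}) \sim_1 T'_c$ for all
$c \in \Cc$.
\end{lem}
\begin{proof}
We work in the graph $E_\Pp$ of Lemma~\ref{lem:markov}. Choose mutually orthogonal projections $q_v
\in B^\circ$ with $[q_v] = f[v]$. By~\eqref{eq:monoid} we can write $q_v = \sum_{r(e) = v} q_e$
with $[q_e] = \ell(e)f[s(e)]$. Choose partial isometries $t_e$ of degree $\ell(e)$ from $q_{s(e)}$
to $q_e$. Any such choice defines a graded homomorphism that induces $f$.

With $k$ as in Lemma~\ref{lem:markov}(1), the initial projection of $T_c'^kT_c'T_c'^{*k}$ has class
$f[v_c]$. So $T_c'^kT_c'T_c'^{*k} \sim_1 S_c$ for some isometry $S_c$ in $q_{v_c}Bq_{v_c}$. Since
$S_c$ and $t_{\gamma_c}$ have the same degree, cancellation gives a neutral unitary $u_c$ in this
corner with $S_c = u_ct_{\gamma_c}$. Replace $t_e$ by $u_ct_e$ whenever $r(e) = v_c$. The
$\gamma_c$ are simple and disjoint, so the resulting homomorphism takes each $s_{\gamma_c}$ to
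$S_c$.
\end{proof}

We turn to uniqueness. Let $\phi,\psi : A \to B$ be graded homomorphisms that induce the same map
on $K(E,\ell)$. A \emph{transport} over a vertex $v$ is a neutral partial isometry from $\phi(p_v)$
to $\psi(p_v)$. Transports exist, and any two over $v$ are joined by a chain of $n$ steps of size
at most $4/n$. If $w = (w_v)_{v \in E^0}$ is a family of transports, then so is
\[
\Theta(w)_v := \sum_{e \in vE^1} \psi(s_e)\,w_{s(e)}\,\phi(s_e)^*.
\]
The summands have orthogonal initial projections and orthogonal final projections, so $\Theta$ does
not increase distances. We seek approximate fixed points of $\Theta$. We first find them away from
short closed paths.

\begin{lem}\label{lem:tower}
Let $n \ge 1$, and let $V \subseteq E^0$ be a finite set such that no closed path of length at most
$n$ has all of its vertices in $V$. There is a rule that extends each family of transports
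$(w_u)_{u \notin V}$ to a family $w$ with $\|w_v - \Theta(w)_v\| \le 4/n$ for all $v \in V$. Under
this rule, $w_v$ depends on $w_u$ only if there is a path of length at most $n$ from $u$ to $v$.
\end{lem}
\begin{proof}
We may assume that $V$ is nonempty. Enumerate it as $v_1, v_2, \dots$, and put $k = n|V|$. Given a
finite path with all of its vertices in $V$, mark positions in its vertex sequence in stages. At
stage $i$, mark each occurrence of $v_i$ that is not within distance $n$ of a position marked at an
earlier stage. By hypothesis, occurrences of the same vertex are more than $n$ apart. So distinct
marks are more than $n$ apart, and every position is within $n$ of a mark. Whether a position is
marked depends only on the vertices within distance $k$ of it.

Let $D = \bigcup_{u \notin V} Z(u)$. Let $U$ consist of those $z \in E^\infty$ such that $z_1\cdots
z_{2k}$ has all of its vertices in $V$ and has its middle position marked. Put
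\[
h(z) = \min\{j \ge 0 : \sigma^jz \in U \cup D\}, \qquad N = 2k + 2n.
\]
If $z \in U$, then $h(\sigma z) \ge n$. If all the vertices of $z_1 \cdots z_N$ lie in $V$, then
$h(z) \le 2n$. So $h \le N$ everywhere. Partition $E^\infty$ by reading each path up to its first
vertex outside $V$, or for $N$ edges, whichever comes first. This is a Markov partition, it does
not subdivide $Z(u)$ for $u \notin V$, and $h$ is constant on its members. It suffices to find the
transports over these members and add them up. So after passing to the corresponding graph we may
regard $h$ as a function on the vertices. It vanishes off $V$, and for each edge $e$ with $r(e) \in
V$,
\[
\text{either}\quad h(r(e)) = h(s(e)) + 1, \qquad\text{or}\quad h(r(e)) = 0 \text{ and } h(s(e)) \ge n.
\]

A family $a$ of transports over the vertices of height $0$ extends, by recursion on $h$, to a
unique family $\bar a$ such that $\bar a_v = \Theta(\bar a)_v$ whenever $h(v) > 0$. The map $a
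\mapsto \bar a$ does not increase distances. Fix one such family $b$. For $h(v) = 0$, put $a_v =
w_v$ if $v \notin V$, and put $a_v = \Theta(\bar b)_v$ if $v \in V$. Choose a chain $a_v = a_v^0,
a_v^1, \dots, a_v^n = b_v$ with steps of size at most $4/n$, depending only on $v$ and $a_v$. Put
$a^j = b$ for $j > n$, and define
\[
w_v := \big(\,\overline{a^{h(v)}}\,\big)_v \qquad\text{for } v \in V.
\]
If $h(v) = j > 0$, then $\Theta(w)_v = (\overline{a^{j-1}})_v$, which is within $4/n$ of $w_v$. If
$v \in V$ and $h(v) = 0$, then $\Theta(w)_v = \Theta(\bar b)_v = w_v$. Finally, $w_v$ involves a
given transport $w_u$ only if $h(v) < n$ and there is a path of length $h(v)$ from $u$ to $v$.
\end{proof}

To close up a circuit, we must be able to accept whatever transport the rest of the graph feeds
into it.

\begin{lem}\label{lem:loop}
Let $T \approx T'$ be corner isometries in $B$, and let $y$ be a neutral partial isometry from $W =
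T^*T - TT^*$ to $W' = T'^*T' - T'T'^*$. For each $\varepsilon > 0$ there is a neutral partial
isometry $w$ from $T^*T$ to $T'^*T'$ such that $\|w - y - T'wT^*\| < \varepsilon$.
\end{lem}
\begin{proof}
Take a neutral $u$ from $T^*T$ to $T'^*T'$ with $\|uT - T'u\|$ small. Then $\|uW - W'u\|$ is small.
So we may assume that the polar part $y_0$ of $W'uW$ goes from $W$ to $W'$, and that $\|u - y_0 -
T'uT^*\| < \varepsilon/2$. Choose neutral unitaries $z_0 = y_0^*y, z_1, \dots, z_m = W$ of $WBW$
with $\|z_j - z_{j+1}\| < \varepsilon/2$, and put
\[
z = \sum_{j < m} T^jz_jT^{*j} + T^mT^{*m}.
\]
Then $\|z - z_0 - TzT^*\| < \varepsilon/2$. So $w = uz$ is within $\varepsilon$ of $(y_0 +
T'uT^*)(z_0 + TzT^*) = y + T'wT^*$.
\end{proof}

\begin{prp}\label{prp:unique}
Let $V_0 \subseteq E^0$ be finite, let $n \ge 1$, and let $\Cc$ be the set of circuits of length at
most $n$ with all of their vertices in $V_0$. Suppose that each $c \in \Cc$ has a trap $P_c$ such
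that $\phi(s_cp_{P_c}) \approx \psi(s_cp_{P_c})$. Then there is a unitary $u \in B^\circ + \CC 1$
such that $\|u\phi(s_e)u^* - \psi(s_e)\| \le 4/n$ for all $e \in V_0E^1$.
\end{prp}
\begin{proof}
We work in the graph $E_\Pp$ of Lemma~\ref{lem:markov}. By part (1) of that lemma,
$\phi(s_{\gamma_c}) \approx \psi(s_{\gamma_c})$. Let $V_1$ be the set of members of $\Pp$ contained
in $\bigcup_{v \in V_0} Z(v)$. Let $O \subseteq V_1$ be the set of vertices on the $\gamma_c$, and
put $V = V_1 \setminus O$. A closed path of length at most $n$ within $V$ would give a point
$\sigma^j(c^\infty)$, with $c \in \Cc$, in a member of $V$. Part (2) excludes this, so
Lemma~\ref{lem:tower} applies to $V$.

Choose transports off $V$ arbitrarily, and extend them by Lemma~\ref{lem:tower}. Let $y_c$ be the
sum of the terms of $\Theta(w)_{v_c}$ that come from edges not on $\gamma_c$. By part (4), $y_c$
does not depend on the transports chosen over $O$. By part (3), $y_c$ is a partial isometry from
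$\phi(p_{v_c} - s_{\gamma_c}s_{\gamma_c}^*)$ to $\psi(p_{v_c} - s_{\gamma_c}s_{\gamma_c}^*)$. So
Lemma~\ref{lem:loop} lets us choose new transports $w_{v_c}$ with
\[
\|w_{v_c} - y_c - \psi(s_{\gamma_c})w_{v_c}\phi(s_{\gamma_c})^*\| \le 4/n.
\]
Going around $\gamma_c$, define new transports over its remaining vertices by $w_v = \Theta(w)_v$.
Now extend to $V$ again by the same rule. The $y_c$ are unchanged, so $\|w_v - \Theta(w)_v\| \le
4/n$ for all $v \in V_1$.

Adding up the transports over the members of $\Pp$ gives transports $w_v$ over the vertices of $E$,
and these satisfy the same estimate for $v \in V_0$. For $e \in V_0E^1$ we have
$\Theta(w)_{r(e)}\phi(s_e) = \psi(s_e)w_{s(e)}$. So any unitary $u \in B^\circ + \CC 1$ that
extends the sum of the $w_v$ over $V_0 \cup s(V_0E^1)$ will do.
\end{proof}

It remains to deal with individual circuits, and here there is a dichotomy.

\begin{dfn}
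A point $y \in E^\infty$ is \emph{rigid} if it has a compact open neighbourhood $U$ such that there
is no arrow of trivial degree from $y$ to another point of $U$. We then say that $U$
\emph{isolates} $y$. A circuit $c$ is rigid if $c^\infty$ is.
\end{dfn}

Rigidity is preserved by arrows of any degree. Suppose that a circuit $c$ is not rigid, and put $x
= \ell(c)$ and $a = [r(c)]$. There is an arrow of trivial degree from $c^\infty$ to a point of some
set $Z(c^j) \setminus Z(c^{j+1})$. For large $k$ it extends to an injection of $Z(c^{j+k})$ into
that set. Hence
\begin{equation}\label{eq:nonrigid}
x^ka \le a - xa \qquad\text{for all large } k.
\end{equation}
The next lemma shows that the hypothesis of Proposition~\ref{prp:unique} is automatic for such
circuits.

\begin{lem}\label{lem:berg}
Let $T$ and $T'$ be corner isometries in $B$ of degree $x$ with $[T^*T] = [T'^*T'] = a$.
If~\eqref{eq:nonrigid} holds, then $T \approx T'$.
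\end{lem}
\begin{proof}
Fix $\varepsilon > 0$. We first need some linear algebra. Let $e_0, \dots, e_N$ be the standard
basis of $\CC^{N+1}$. Define $J$ by $Je_0 = e_0$, $Je_N = 0$, and $Je_j = e_{j+1}$ for $1 \le j <
N$. We claim that for large $N$ there is an orthonormal basis $f_0 = e_1, f_1, \dots, f_N = e_N$
such that the operator given by $J'f_j = f_{j+1}$ and $J'f_N = 0$ satisfies $\|J - J'\| <
\varepsilon$.

Let $C$ be the unitary that agrees with $J$ on $e_N^\perp$ and has $Ce_N = e_1$. It has an
orthonormal eigenbasis $\eta_0 = e_0, \eta_1, \dots, \eta_N$ with $C\eta_r = e^{2\pi ir/N}\eta_r$
and $e_1 = N^{-1/2}\sum_{r=1}^N \eta_r$. Put $C'\eta_r = e^{2\pi ir/(N+1)}\eta_r$ and $f_0 =
(N+1)^{-1/2}\sum_{r=0}^N \eta_r$. The vectors $f_j = C'^jf_0$ form an orthonormal basis. As $N \to
\infty$, both $\|C - C'\|$ and $\|f_0 - e_1\|$ tend to $0$, and hence so does $\|f_N - e_N\| =
\|C'^*f_0 - C^*e_1\|$. Moving the basis by a unitary close to $1$ proves the claim.

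Now we may assume that $T^*T = T'^*T'$, and we work in the corner with this projection as its unit.
Put $W = 1 - TT^*$ and $W' = 1 - T'T'^*$. By~\eqref{eq:nonrigid} there are $k > 1 + 4/\varepsilon$
and isometries $Y, Y'$ of degree $x^k$ with $YY^* \le W$ and $Y'Y'^* \le W'$. Put $L = k + N - 1$,
and
\[
Y_0 = T^L, \qquad Y_j = T^{j-1}YT^{N-j} \quad (1 \le j \le N).
\]
These are isometries of degree $x^L$ with orthogonal ranges. Write $Y(\xi) = \sum_j \xi_jY_j$ for
$\xi \in \CC^{N+1}$, and put $R = \sum_j Y_jY_j^*$ and $\Pi = R - Y_NY_N^*$. Define $Y'_j$ and
$Y'(\xi)$ similarly. Then
\begin{equation}\label{eq:J}
TY(\xi) = Y(J\xi)T \quad\text{and}\quad T'Y'(\xi) = Y'(J\xi)T' \qquad\text{for } \xi \perp e_N.
\end{equation}

Choose neutral partial isometries $y$ from $W$ to $W'$, and $\bar y$ from $W - YY^*$ to $W' -
Y'Y'^*$. Define neutral unitaries by $u_0 = 1$ and $u_{j+1} = y + T'u_jT^*$. Then $u_{j+1}T =
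T'u_j$ and $u_{j+1}W = y$. Put
\[
y_j = \bar y + Y'u_{N-1}Y^* \quad (0 \le j < N), \qquad y_N = \bar y + Y'u_NY^*.
\]
Continue with neutral partial isometries $y_{N+1}, \dots, y_L = y$ from $W$ to $W'$ such that
$\|y_{j+1} - y_j\| < \varepsilon$ for $N \le j < L$. The neutral unitary
\[
G = \sum_{j < L} T'^jy_jT^{*j} + T'^Lu_1T^{*L}
\]
satisfies $GY_0 = Y_0'u_1$, and $GY_j = Y'_ju_{j-1}$ for $1 \le j \le N$. Hence
\[
U = G(1 - R) + \sum_{j=0}^N Y'(f_j)\,u_j\,Y(f_j)^*
\]
is also a neutral unitary. We estimate $UT - T'U$ separately on $\Pi$ and on $1 - \Pi$.

Let $\mathbf u = \sum_j f_jf_j^* \otimes u_j$. By~\eqref{eq:J}, $\|(UT - T'U)\Pi\| \le \|\mathbf
u(J \otimes T) - (J \otimes T')\mathbf u\|$. The right-hand side vanishes when $J$ is replaced by
$J'$, so it is less than $2\varepsilon$.

Next, we have $UY_1 = Y'_1 = GY_1$. For $j \ne 1$, the vector $e_j$ lies in the span of $f_1,
\dots, f_N$, so $UY_jW = Y'_jy = GY_jW$. Thus $U - G$ is supported on $\sum_{j \ne 1}
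Y_jTT^*Y_j^*$, which is $T\Pi T^*$ by~\eqref{eq:J}. Hence $UT(1 - \Pi) = GT(1 - \Pi)$. Also $U(1 -
\Pi) = G'(1 - \Pi)$, where $G'$ is given by the formula for $G$ with $y_{N-1}$ replaced by $y_N$.
We compute that
\[
(GT - T'G')(1 - T^LT^{*L}) = \sum_{j=N}^{L-1} T'^{j+1}(y_{j+1} - y_j)T^{*j},
\]
and this has norm less than $\varepsilon$. Since $1 - \Pi \le 1 - T^LT^{*L}$, we conclude that
$\|UT - T'U\| < 3\varepsilon$.
\end{proof}

Example~\ref{ex:O2} shows that the conclusion of Lemma~\ref{lem:berg} fails for rigid circuits.
What saves us is that they can be recovered from the invariant. For $y \in E^\infty$, let
\[
\Ff_y := \{b \in K(E,\ell) : b \ge [V] \text{ for some compact open neighbourhood $V$ of $y$}\}.
\]

\begin{lem}\label{lem:filter}
Let $y \in E^\infty$ be rigid.
\begin{enumerate}
\item For $z \in E^\infty$ and $g \in \Gamma$, we have $\Ff_y = g\Ff_z$ if and only if there is an
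    arrow of degree $g$ from $z$ to $y$.
\item There is a rigid point $y' \in F^\infty$ such that $f(\Ff_y) = \Ff_{y'}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $U$ isolate $y$.

(1) The ``if'' direction is clear. Suppose that $\Ff_y = g\Ff_z$. By (S2) there are a neighbourhood
$V_0$ of $z$ and an injection $V_0 \to U$ of degree $g$. Since $U$ isolates $y$, this injection
sends to $y$ every point of $V_0$ that has an arrow of degree $g$ to $y$. So there is at most one
such point. On the other hand, for each compact open neighbourhood $V \subseteq V_0$ of $z$, (S2)
gives an injection of degree $g^{-1}$ from a neighbourhood of $y$ into $V$. So each $V$ contains
such a point, and this point must be $z$.

(2) For $0 \le b \le [U]$, use (S1) to choose $V \subseteq U$ with $[V] = b$. Put $t(b) = 1$ if $y
\in V$, and $t(b) = 0$ otherwise. By (S2) and rigidity, this does not depend on $V$. By (S1), $t(b
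+ b') = t(b) + t(b')$ when $b + b' \le [U]$. Choose $U' \subseteq F^\infty$ with $[U'] = f[U]$. Then
$V' \mapsto t(f^{-1}[V'])$ is a finitely additive $\{0,1\}$-valued probability measure on the
compact open subsets of $U'$. So it is the point mass at some $y' \in U'$. The set $\Ff_y$ is the
upward closure of $t^{-1}(1)$, and by (S1) the set $\Ff_{y'}$ is the upward closure of
$f(t^{-1}(1))$. So $f(\Ff_y) = \Ff_{y'}$. An arrow of trivial degree from $y'$ to another point of
$U'$ would give two disjoint subsets of $U'$ with the same class, one of which contains $y'$. This
is impossible, so $y'$ is rigid.
\end{proof}

\begin{lem}\label{lem:match}
There is a bijection $c \mapsto \bar c$ from the rigid circuits of $E$ to those of $F$ with the
following property. For each $c$ there are $g \in \Gamma$, a sign $\epsilon \in \{1,-1\}$, and traps
$P_c$ and $P_{\bar c}$ such that
\[
\ell(c) = g\,\ell(\bar c)^\epsilon g^{-1} \qquad\text{and}\qquad f[P_c] = g[P_{\bar c}].
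\]
If $\epsilon = -1$, then $cP_c = P_c$ and $\bar cP_{\bar c} = P_{\bar c}$.
\end{lem}
\begin{proof}
Let $c$ be rigid, and put $x = \ell(c)$. Since $\ell$ is acyclic, $x$ has infinite order. By
Lemma~\ref{lem:filter}(1), the stabiliser of $\Ff_{c^\infty}$ in $\Gamma$ is $\langle x\rangle$.
Write $f(\Ff_{c^\infty}) = \Ff_y$ with $y$ rigid. Then there is an arrow of degree $x \ne 1$ from
$y$ to itself. So $y = \mu\bar c^\infty$ for some path $\mu$ and rigid circuit $\bar c$, and
$f(\Ff_{c^\infty}) = g\Ff_{\bar c^\infty}$ with $g = \ell(\mu)$. By Lemma~\ref{lem:filter}(1), a
rigid circuit $d$ is determined by the $\Gamma$-orbit of $\Ff_{d^\infty}$. So $c \mapsto \bar c$ is
well defined, and the same construction for $f^{-1}$ gives its inverse. Comparing stabilisers shows
that $g\ell(\bar c)g^{-1} = x^\epsilon$ with $\epsilon = \pm 1$.

Put $a = f[r(c)]$ and $b = g[r(\bar c)]$. The sequences $(x^na)_{n \ge 0}$ and $(x^{\epsilon
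n}b)_{n \ge 0}$ are decreasing, and they have the same upward closure.

Suppose that $\epsilon = -1$. Choose $m$ and $L$ with $x^La \le x^{-m}b \le a$. Since $b \le xb$, we
obtain $x^La \le x^{L+1}x^{-m}b \le x^{L+1}a$. So $xa = a$. By symmetry $xb = b$, and then $a = b$.
Nonempty compact open sets have nonzero classes, so $P_c = Z(r(c))$ and $P_{\bar c} = Z(r(\bar c))$
have the required properties.

Now suppose that $\epsilon = 1$. Choose $L$ and $n$ such that $a' := x^La$ satisfies $x^nb \le a'
\le b$, and put $P_c = Z(c^L)$. We construct traps $Q_0 = Z(r(\bar c)), Q_1, \dots, Q_n$ for $\bar
c$ such that $b_i := g[Q_i]$ satisfies
\[
a' \le b_i \le x^{i-n}a'.
\]
Given $Q_i$ with $i < n$, each of $xb_i$ and $a'$ is dominated by each of $b_i$ and $x^{i+1-n}a'$.
Let $b_{i+1}$ interpolate between these two pairs. Since $g[\bar cQ_i] = xb_i \le b_{i+1} \le b_i$,
(S1) gives a compact open set $Q_{i+1}$ with $\bar cQ_i \subseteq Q_{i+1} \subseteq Q_i$ and
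$g[Q_{i+1}] = b_{i+1}$. Any such set is a trap. At the last step $b_n = a' = f[P_c]$, so we take
$P_{\bar c} = Q_n$.
\end{proof}

We can now assemble the proof.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By our reductions, it suffices to find a graded isomorphism $A \to B$ that induces $f$. Fix the
data of Lemma~\ref{lem:match} for every rigid circuit $c$ of $E$. Put $T_c = s_cp_{P_c}$ and
$T_{\bar c} = s_{\bar c}p_{P_{\bar c}}$. If $\epsilon = -1$, these are unitaries in their corners,
and we write $T^{-1}$ for $T^*$. Say that a graded homomorphism $\phi : A \to B$ \emph{respects}
the pair $(c,\bar c)$ if $\phi(T_c) \sim_g T_{\bar c}^\epsilon$. Say that $\psi : B \to A$ respects
it if $\psi(T_{\bar c}) \sim_{g^{-1}} T_c^\epsilon$. Both properties survive conjugation by neutral
unitaries. If both hold, then
\begin{equation}\label{eq:respect}
\psi\phi(T_c) \sim_1 T_c \qquad\text{and}\qquad \phi\psi(T_{\bar c}) \sim_1 T_{\bar c}.
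\end{equation}
Lemma~\ref{lem:exist}, applied with $T'_c = \lambda_gT_{\bar c}^\epsilon\lambda_g^*$, shows that
any finite set of pairs is respected by some $\phi$ that induces $f$. By symmetry, it is also
respected by some $\psi$ that induces $f^{-1}$.

Let $X \subseteq A$ be finite and let $\varepsilon > 0$. We claim that there is a finite set
$\Rr(X,\varepsilon)$ of pairs with the following property. If $\phi$ and $\psi$ induce $f$ and
$f^{-1}$ and both respect $\Rr(X,\varepsilon)$, then there is a unitary $u \in A^\circ + \CC 1$ with
$\|u\psi\phi(a)u^* - a\| < \varepsilon$ for $a \in X$. To see this, note that the $s_e$ generate
$A$. So for sufficiently large $V_0$ and $n$, depending only on $X$ and $\varepsilon$, it is enough
to verify the hypothesis of Proposition~\ref{prp:unique} for $\psi\phi$ and the identity map. Let
$\Rr(X,\varepsilon)$ consist of the pairs that come from the rigid circuits in that proposition.
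For these circuits the hypothesis holds by~\eqref{eq:respect}. For the others it holds, with trap
$Z(r(c))$, by Lemma~\ref{lem:berg}. This proves the claim. In the same way we obtain sets
$\Rr(Y,\varepsilon)$ for finite $Y \subseteq B$.

Now choose finite sets and homomorphisms in the order $X_1, \phi_1, Y_1, \psi_1, X_2, \phi_2,
\dots$ as follows. The sets $X_k \subseteq A$ and $Y_k \subseteq B$ increase, have dense unions, and
satisfy $Y_k \supseteq \phi_k(X_k)$ and $X_{k+1} \supseteq \psi_k(Y_k)$. The map $\phi_k$ induces
$f$ and respects $\Rr(X_k, 2^{-k})$ and, if $k > 1$, $\Rr(Y_{k-1}, 2^{1-k})$. The map $\psi_k$
induces $f^{-1}$ and respects $\Rr(X_k, 2^{-k})$ and $\Rr(Y_k, 2^{-k})$. By the claim, we can
conjugate each map by a neutral unitary as soon as it is chosen, so that
\[
\|\psi_k\phi_k(a) - a\| < 2^{-k} \quad (a \in X_k), \qquad \|\phi_{k+1}\psi_k(b) - b\| < 2^{-k} \quad (b \in Y_k).
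\]
Then $\|\phi_{k+1}(a) - \phi_k(a)\| < 2^{1-k}$ for $a \in X_k$, and similarly for the $\psi_k$. So,
as in Elliott's intertwining argument, the two sequences converge pointwise to mutually inverse
homomorphisms. The limits are graded, and they induce $f$ and $f^{-1}$.
\end{proof}

\section{Some consequences}

We first return to the setting of \cite{BLRS}. For a finite labelled graph $E$, let $L_E$ be the
matrix over $\ZZ\Gamma$ with entries $L_E(v,w) = \sum_{e \in vE^1w} \ell(e)$. Let $\one$ be the row
vector $(1,\dots,1)$.

\begin{cor}\label{cor:toeplitz}
Let $E$ and $F$ be finite graphs labelled by $\Gamma$, and suppose that some homomorphism $\chi :
\Gamma \to \RR$ is strictly positive on every label. There is a graded isomorphism $\Tt C^*(E) \cong
\Tt C^*(F)$ if and only if, for some identification of $E^0$ with $F^0$, there is an invertible
matrix $U$ over $\ZZ\Gamma$ such that
\[
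(I - L_E)U = I - L_F \qquad\text{and}\qquad \one U = \one.
\]
\end{cor}
\begin{proof}
By Remark~\ref{rmk:toeplitz} and~\eqref{eq:monoid}, the invariant of $\Tt C^*(E)$ is the module of
row vectors $(\ZZ\Gamma)^{E^0}$, and the unit has class $\one$. The positive cone is generated by
the translates of the standard basis vectors and of the rows $\Delta_v$ of $I - L_E$. The series
$N_E = \sum_{n \ge 0} L_E^n$ inverts $I - L_E$ over the ring of formal sums that have finitely many
terms in each set $\{\chi \le R\}$.

We claim that $m$ is positive if and only if $mN_E$ has nonnegative coefficients. Necessity is
clear. For sufficiency, take $R$ larger than the values of $\chi$ on the support of $m$, and let $k$
be the part of $mN_E$ supported in $\{\chi \le R\}$. Then $m - k(I - L_E)$ is supported in $\{\chi >
R\}$, where it agrees with $kL_E$. So it has nonnegative coefficients, and $m$ is positive.

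If $U$ is as in the statement, then $UN_F = N_E$. So $m \mapsto mU$ is a unital order isomorphism,
and Theorem~\ref{thm:main} applies. Conversely, let $m \mapsto mU$ be a unital order isomorphism.
The minimal nonzero positive elements are the $g\Delta_v$. So for a suitable identification of the
vertices, $(I - L_E)U = D(I - L_F)$ for a diagonal matrix $D$ with entries in $\Gamma$. Then $\one
N_ED = \one UN_F = \one N_F$. In each entry of $\one N_E$ and of $\one N_F$, the term on which
$\chi$ is least is $1$. So $D = I$.
\end{proof}

For a torus action, the only candidate for $U$ is the matrix of rational functions $(I -
L_E)^{-1}(I - L_F)$. So conjugacy can be decided by a finite calculation.

Next we consider flows. A function $\omega : E^1 \to \RR$ determines the \emph{generalised gauge
flow} $\alpha^\omega_t(s_e) = e^{it\omega(e)}s_e$. By a \emph{Markov chain} $(E,p)$ we mean a finite
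strongly connected graph $E$, not a single cycle, with a function $p : E^1 \to (0,1]$ such that
$\sum_{e \in vE^1} p(e) = 1$ for every $v$. It determines a state $\varphi_p$ of $C^*(E)$ by
$\varphi_p(s_\mu s_\nu^*) = \delta_{\mu,\nu}\,p(\mu)/|E^0|$.

\begin{cor}\label{cor:flows}
Let $\omega$ and $\omega'$ be real labellings of countable graphs $E$ and $F$ for which no closed
path has weight $0$. Regard both as labellings by the subgroup of $\RR$ that their values generate.
Then $\alpha^\omega$ and $\alpha^{\omega'}$ are conjugate if and only if $K(E,\omega) \cong
K(F,\omega')$ as scaled ordered modules. If $\omega = -\log p$ and $\omega' = -\log q$ for Markov
chains $(E,p)$ and $(F,q)$, then this holds if and only if some isomorphism $C^*(E) \to C^*(F)$
carries $\varphi_p$ to $\varphi_q$.
\end{cor}
\begin{proof}
The homogeneous subspaces are the eigenspaces of the flow. So an isomorphism intertwines the flows
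exactly when it is graded, and Theorem~\ref{thm:main} gives the first statement. The state
$\varphi_p$ is the unique KMS$_1$ state of $\alpha^\omega$ (see \cite{CT}), so conjugacies preserve
these states. Conversely, the GNS representation of $\varphi_p$ is faithful, and in it
$\alpha^\omega_{-t}$ is the modular group. So a state-preserving isomorphism intertwines the flows.
\end{proof}

Square matrices $M$ and $M'$ over $\NN G$ are \emph{shift equivalent} if there are matrices $R$ and
$S$ over $\NN G$, and $k \ge 1$, such that
\[
MR = RM', \qquad SM = M'S, \qquad RS = M^k, \qquad SR = M'^k.
\]
When $G \subseteq \RR_{>0}$ and the matrices record transition probabilities, this is the shift
equivalence of Markov chains studied in \cite{MT, PT}.

\begin{cor}\label{cor:SE}
Let $E$ and $F$ be finite graphs with no sources or sinks, and with arbitrary labellings $\ell$ by a
group $G$. Grade their $C^*$-algebras by $G \times \ZZ$, giving $s_e$ degree $(\ell(e),1)$. The
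graded stabilisations are graded isomorphic if and only if $L_E$ and $L_F$ are shift equivalent over
$\NN G$.
\end{cor}
\begin{proof}
The labellings by $G \times \ZZ$ are acyclic. By~\eqref{eq:monoid}, the invariant for $E$ is the
ordered direct limit of $(\ZZ G)^{E^0}$ under right multiplication by $L_E$, and $-1 \in \ZZ$ acts
as $L_E$. The rest is Krieger's argument \cite{Kri80}. A shift equivalence induces an isomorphism of
these limits. Conversely, an isomorphism and its inverse are given, up to the action of $\ZZ$, by
matrices $R$ and $S$ over $\NN G$. The four equations hold in the limits. So they hold exactly, with
a larger $k$, once $R$ and $S$ are multiplied on the right by high powers of $L_F$ and $L_E$. Now
apply Theorem~\ref{thm:main}(\ref{it:stable}).
\end{proof}

The theorem can also be read as a classification of group actions on AF algebras. It requires
neither amenability nor a Rokhlin property.

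\begin{cor}\label{cor:AF}
Let $\Gamma$ act freely on countable graphs $E$ and $F$ that have no closed paths. The induced
actions on $C^*(E) \otimes \Kk$ and $C^*(F) \otimes \Kk$ are cocycle conjugate if and only if
$K_0(C^*(E))$ and $K_0(C^*(F))$ are $\Gamma$-equivariantly order isomorphic.
\end{cor}
\begin{proof}
Necessity is clear. A graph with a free action is a skew product over its quotient \cite{GT}. So
the two actions are $\Ad\lambda$ on algebras $\widetilde A^\circ$ and $\widetilde B^\circ$ that come
from acyclic labellings. Theorem~\ref{thm:main}(\ref{it:stable}) gives a graded isomorphism $\Phi :
\widetilde A \to \widetilde B$. Its restriction to $\widetilde A^\circ$ is a cocycle conjugacy, with
cocycle $g \mapsto \Phi(\lambda_g)\lambda_g^*$.
\end{proof}

\begin{exm}
The hypothesis of acyclicity cannot be dropped from Theorem~\ref{thm:main}. Let $\Gamma$ be trivial,
let $E$ be a single vertex, and let $F$ be a single loop. The algebras $\CC$ and $C(\TT)$ have the
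same scaled ordered $K_0$-group, but they are not isomorphic. So labellings that are trivial on some
closed path call for a larger invariant, and we have not classified them.
\end{exm}

\end{document}
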